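# Nonlinear Landau damping to King models and polytropes: the final-state problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct solutions of the three-dimensional gravitational Vlasov–Poisson system that relax by phase mixing, as $t\to\infty$, to any given King model or polytrope of index $1\le k<7/2$. The asymptotic profile may be any admissible element of a dense linear space of Gevrey functions. It need not be small or symmetric, and it determines the solution uniquely. The density and the force converge at a stretched exponential rate. There is no external potential, and we make no assumption on the period function or on the absence of oscillating modes.

## 1. Introduction

### 1.1 Setting

We study
$$
\partial_tf+v\cdot\nabla_xf-\nabla U[f]\cdot\nabla_vf=0,\qquad U[f]=-|x|^{-1}*\rho[f],\qquad \rho[f]=\int f\,dv, \tag{1}
$$
for $z=(x,v)\in\mathbb R^6$. A *solution* is a nonnegative function satisfying (1) that is Lipschitz and compactly supported on bounded time intervals.

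Every nonnegative, compactly supported Lipschitz datum launches a unique global solution, which is transported by a measure-preserving $C^1$ flow [Pf, LP, Lo]. The usual statement is for $C_c^1$ data. The Lipschitz case follows by mollification, since the a priori bounds involve only the support and the $W^{1,\infty}$ norm.

Throughout, $f_0\not\equiv0$ is a compactly supported, spherically symmetric steady state
$$f_0=\varphi(E),\qquad E=\tfrac12|v|^2+U_0(|x|),\qquad U_0=U[f_0],\qquad \rho_0=\rho[f_0].$$
We assume that $\varphi$ is locally Lipschitz, vanishes on $[E_0,\infty)$, and is real analytic with $\varphi'<0$ on $(-\infty,E_0)$. This covers all King models $\varphi=(e^{E_0-E}-1)_+$ and all polytropes $\varphi=(E_0-E)_+^k$ with $1\le k<7/2$.

Let $\Phi_t$ be the flow of $D=v\cdot\nabla_x-\nabla U_0\cdot\nabla_v$, and let $X_t$ be its position component. Write
$$r=|x|,\quad L=|x\times v|^2,\quad \Omega=\{E<E_0\},\quad \Omega^*=\Omega\cap\{L>0\},\quad h^t=h\circ\Phi_{-t},\quad\langle t\rangle=1+|t|.$$
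Let $L_0^2$ be the orthogonal complement in $L^2(\Omega)$ of the $\Phi$-invariant functions. For $0<\gamma<1$, let $\mathcal G^\gamma$ be the space of real $h\in C_c^\infty(\Omega^*)$ such that $|\partial^\beta h|\le C^{1+|\beta|}(|\beta|!)^{1/\gamma}$ for some $C$ and all $\beta$.

Lynden-Bell [LB] proposed that galaxies relax by phase mixing. The *final-state problem* asks whether a prescribed mixing state $f_0+h^t$ is the asymptotic state of a solution of (1). The condition $h\in L_0^2$ is necessary for $f_0+h^t$ to converge weakly to $f_0$.

### 1.2 Results

**Theorem.** *Let $4/5<\gamma<1$. The linear space $\mathcal D_\gamma\subset\mathcal G^\gamma\cap L^2_0$ defined in Section 3 has the following properties.*

*(a) It is dense in $L_0^2$, and it contains every spherically symmetric element of $\mathcal G^\gamma\cap L_0^2$.*

*(b) For each $h\in\mathcal D_\gamma$ with $f_0+h\ge0$ there are a solution $f$ of (1), supported in a fixed compact set for $t\ge0$, and constants $C,c>0$ such that for all $t\ge0$*
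$$
\|f(t)-f_0-h^t\|_\infty+\|\rho[f(t)]-\rho_0\|_\infty+\|\nabla U[f(t)]-\nabla U_0\|_\infty\le Ce^{-ct^\gamma}. \tag{2}
$$
*No other solution has these properties, for any choice of the compact set and the constants.*

*(c) For such $h$ and small $\varepsilon>0$, the solution $f^\varepsilon$ associated with $\varepsilon h$ satisfies (2) with right side $C\varepsilon e^{-ct^\gamma}$, where $C,c$ are independent of $\varepsilon$. Moreover $f^\varepsilon(0)\to f_0$ in $L^\infty\cap H^1$ as $\varepsilon\to0$.*

Thus the nonlinear wave operator $h\mapsto f(0)$ exists and is injective.

**Corollary.** *If $h\ne0$, then $f(t)\rightharpoonup f_0$ in $L^2$, $\|f(t)-f_0\|_2\to\|h\|_2$, and $\|\nabla_vf(t)\|_2\ge ct$ for large $t$. Every $L^\infty\cap H^1$ neighbourhood of $f_0$ contains data of such solutions whose potential is not constant on any interval $[t_1,\infty)$.*

We do not prove that *all* data near $f_0$ relax. We also do not claim that the threshold $4/5$ is optimal.

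### 1.3 Previous results

For *homogeneous* equilibria on the torus, damped solutions were first constructed from final data by Caglioti–Maffei [CM]; see also [HV]. Mouhot–Villani [MV] solved the Cauchy problem. Gevrey wave operators are constructed in [IPWW, BCGIR].

For galaxies and other equilibria with trapped orbits, the best previous results are the following.

- **Orbital stability** is known [GR, LMR], but it gives no convergence.
- **Pure transport.** Hadžić–Rein–Schrecker–Straub [HRSS] prove that the force decays like $t^{-2}\log t$ in spherical symmetry, with circular orbits allowed. They assume that the radial period $T$ satisfies $\partial_ET>0$ and that $\partial_LT$ is small.
- **Linearised equation.** Hadžić–Schrecker [HS] prove algebraic decay for small shells around a point mass, in spherical symmetry. Weder [We] constructs linear wave operators in plane symmetry.
- **Nonlinear equation.** Phase mixing has been proved only on finite time intervals. For radial data of size $\varepsilon$ near vacuum in a Kepler potential, Chaturvedi–Luk [CL] reach time $\varepsilon^{-1}|\log\varepsilon|^{-2}$. Eo [Eo] proves an analogue near Schwarzschild. Faou–Rousset–Seetohul [FRS] reach times of order $\varepsilon^{-1}$ near inhomogeneous states of the HMF model.

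The last three works concern the Cauchy problem. To my knowledge, the Theorem is the first infinite-time nonlinear Landau damping result for an isolated self-gravitating equilibrium.

### 1.4 Method

The starting point is the key idea of [HRSS]. At a fixed position, the angular momentum provides an extra direction in which to integrate by parts against the action-angle phase. This idea was developed further in [CL, HS] near the Kepler potential. We add two ingredients.

First, the required twist condition holds automatically when the density is decreasing (Lemma 1). The proof uses Hénon's variables [He].

Second, integration by parts in $v$ never differentiates the gravitational field. Combined with a velocity-averaging estimate in the spirit of [GLPS], this shows that the echo operator is small at late times, even on fields that are merely $L^2$ (Lemma 6). We therefore need not propagate Gevrey regularity, and we need no decay for the linearised group. Linear growth suffices, and it follows from Antonov's inequality.

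The final step solves backwards from large times and passes to a limit, as in [Me].

## 2. Orbits of the steady state

We have $\rho_0=g(U_0)$ with $g(u)=4\pi\sqrt2\int_u^\infty\varphi(E)\sqrt{E-u}\,dE$. The function $g$ is $C^1$, and $g'<0$ on $(-\infty,E_0)$. It is analytic there: split the integral at a fixed point of $(u,E_0)$ and rescale the first part to $(0,1)$.

It follows that $U_0'>0$ for $r>0$ and that $E_0=U_0(R)<0$ for some $R$. Also, $\rho_0$ is $C^1$ with $\rho_0'<0$ on $(0,R)$, and $U_0$ is analytic on $(0,R)$. Set
$$\alpha(r)=\frac{U_0'(r)}r=4\pi\int_0^1\rho_0(rs)s^2ds,\qquad \kappa^2=4\pi\rho_0+\alpha .$$
Both functions are positive and $C^1$, with negative derivative for $r>0$. The Hessian
$$\nabla^2U_0=\alpha I+(4\pi\rho_0-3\alpha)\,x\otimes x/r^2$$
is Lipschitz, because $4\pi\rho_0-3\alpha=r\alpha'$ is Lipschitz and vanishes at $0$.

Put $\sigma=r^2$ and $Y(\sigma)=2\sigma U_0(\sqrt\sigma)$. Then $Y''(r^2)=\kappa(r)^2/2$, so
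$$Y''>0\ \text{ on }[0,\infty),\qquad Y'''<0\ \text{ on }(0,\infty).$$
Along an orbit,
$$\dot\sigma^2=4\big(2E\sigma-L-Y(\sigma)\big),\qquad \ddot\sigma=4E-2Y'(\sigma). \tag{3}$$
In particular $y=x\cdot v=\dot\sigma/2$ satisfies $D^2y=-\kappa^2y$.

If $E<0$ and $L>0$, then $\sigma$ oscillates between two roots $0<a\le b$, and
$$2E\sigma-L-Y(\sigma)=(\sigma-a)(b-\sigma)\,Y[a,\sigma,b]. \tag{4}$$
Here the second divided difference is
$$Y[a,\sigma,b]=\int_{s_1,s_2\ge0,\ s_1+s_2\le1}Y''\big(s_1a+s_2b+(1-s_1-s_2)\sigma\big)\,ds_1ds_2.$$
The roots determine the conserved quantities:
$$2E=\frac{Y(b)-Y(a)}{b-a},\qquad L=2ab\,\frac{U_0(\sqrt b)-U_0(\sqrt a)}{b-a}. \tag{5}$$
With $\sigma_\theta=a\cos^2\frac\theta2+b\sin^2\frac\theta2$, the radial period and the angle swept during it are
$$T=\int_0^\pi\frac{d\theta}{\sqrt{Y[a,\sigma_\theta,b]}},\qquad \Theta=\sqrt L\int_0^\pi\frac{d\theta}{\sigma_\theta\sqrt{Y[a,\sigma_\theta,b]}}. \tag{6}$$
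These formulas define symmetric analytic functions of $(a,b)\in(0,R^2)^2$, including the circular orbits $a=b$.

Both are analytic functions of $z\in\Omega^*$. This is clear when $a<b$. Near a double root, Weierstrass preparation shows that $a+b$ and $(a-b)^2$ are analytic in $(E,L)$, and a symmetric analytic function is analytic in these two quantities.

Let $\omega=(2\pi/T,\Theta/T)$. Let $\mathrm{Rot}_\theta$ rotate $(x,v)$ by the angle $\theta$ about $x\times v$; this is the Hamiltonian flow of $\sqrt L$. Since $\Phi_Tz=\mathrm{Rot}_\Theta z$, the formula
$$\Gamma_\theta z=\mathrm{Rot}_{\theta_2-\theta_1\Theta/2\pi}\,\Phi_{\theta_1T/2\pi}\,z$$
defines an analytic action of $\mathbb T^2=(\mathbb R/2\pi\mathbb Z)^2$ on $\Omega^*$. It preserves measure, since its generators are combinations of divergence-free fields with invariant coefficients. Moreover,
$$\Phi_tz=\Gamma_{t\omega(z)}z. \tag{7}$$

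For $m\in\mathbb Z^2\setminus\{0\}$, let $O_m$ be the set of $z\in\Omega^*$ such that $\nabla_v(m\cdot\omega)\neq0$ on the whole $\Gamma$-orbit of $z$. It is open and $\Gamma$-invariant.

**Lemma 1 (twist).** *We have $O_{(1,0)}=\Omega^*$. Every $O_m$ has full measure in $\Omega$.*

*Proof.* Since $Y'''<0$, formula (6) gives $\partial_aT>0$ and $\partial_bT>0$ on $(0,R^2)^2$.

Let $\mathcal X=v_\perp\cdot\nabla_v$, where $v_\perp$ is the part of $v$ orthogonal to $x$. Then $\mathcal XE=L/r^2$ and $\mathcal XL=2L$. Suppose $a<b$, and put $\ell=(r^2-a)/(b-a)\in[0,1]$. Differentiating the equation for the roots and using (4), we get
$$\mathcal Xa=\frac{2L}{r^2}\,\frac{\ell}{Y[a,a,b]},\qquad \mathcal Xb=\frac{2L}{r^2}\,\frac{1-\ell}{Y[a,b,b]}. \tag{8}$$
Hence $\mathcal XT$ has a positive lower bound on the noncircular points of any compact subset of $\Omega^*$. By continuity, $\mathcal XT>0$ on all of $\Omega^*$. This proves the first claim.

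Next we show that $m\cdot\omega$ is not constant on $(0,R^2)^2$. Let $a\to0$ with $b$ fixed. The measure $\sqrt{ab}\,\sigma_\theta^{-1}d\theta$ has mass $\pi$ and concentrates at $\theta=0$. By (5), $L/(ab)\to Y[0,0,b]$. Thus $\Theta\to\pi$, and
$$m\cdot\omega\to\frac{\pi(2m_1+m_2)}{T(0,b)}.$$
The function $T(0,b)$ is strictly increasing. If $m\cdot\omega$ were constant, we would therefore have $m_2=-2m_1$ and $m\cdot\omega\equiv0$. On the diagonal $\omega=(\kappa,\sqrt\alpha)$, so $\kappa^2=4\alpha$. This contradicts $\kappa^2-4\alpha=r\alpha'<0$.

By symmetry, neither $\partial_a(m\cdot\omega)$ nor $\partial_b(m\cdot\omega)$ vanishes identically. By analyticity, both are nonzero for almost every $(a,b)$. Consider an orbit with such values $a<b$. At its turning points, (8) gives $\mathcal X(m\cdot\omega)\neq0$. At its other points, $\nabla_vE=v$ and $\nabla_vL=2r^2v_\perp$ are independent. There $v\mapsto(a,b)$ is a submersion, so again $\nabla_v(m\cdot\omega)\ne0$.

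Hence the orbit lies in $O_m$. The submersion property also shows that the excluded points form a null set. ∎

Fix the compact invariant set $\Sigma=\{E\le E_0/2\}$, which is a neighbourhood of $\overline\Omega$.

**Lemma 2.** *On $\Sigma$ we have $|\nabla\Phi_t|\le C\langle t\rangle^4$.*

*Proof.* By continuity it suffices to treat noncircular orbits with $L>0$. On $\Sigma$, the functions $\alpha$, $\kappa$ and $T$ lie between positive constants.

Let $\delta x$ solve the variational equation with initial data of norm one, and put $\xi=x\cdot\delta x$. By (3),
$$\ddot\xi+\kappa^2\xi=2\,\delta E,\qquad \delta\ddot x+\alpha\,\delta x=-\alpha'(r)\frac xr\,\xi,$$
where $\delta E$ is a bounded constant.

Both homogeneous equations have $T$-periodic coefficients. Each has a nonzero solution that is bounded together with its derivative: $x\cdot v$ for the first, and a component of $x$ for the second. Their monodromy matrices $M\in SL_2(\mathbb R)$ therefore satisfy $|\operatorname{tr}M|\le2$, and they are uniformly bounded. Writing $\operatorname{tr}M=2\cos\vartheta$, we have
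$$M^n=\frac{\sin n\vartheta}{\sin\vartheta}M-\frac{\sin(n-1)\vartheta}{\sin\vartheta}I,$$
with the obvious limits when $\sin\vartheta=0$. Both propagators are thus $O(\langle t-s\rangle)$, uniformly in the orbit. Duhamel's formula gives $|\xi|\le C\langle t\rangle^2$, and then $|\delta x|+|\delta\dot x|\le C\langle t\rangle^4$. ∎

## 3. Final states and their mixing

Define
$$\hat h_m(z)=(2\pi)^{-2}\int_{\mathbb T^2}h(\Gamma_\theta z)e^{-im\cdot\theta}d\theta .$$
The decomposition $h=\sum\hat h_m$ is orthogonal in $L^2$. By (7),
$$h^t=\sum_m e^{-it\,m\cdot\omega}\,\hat h_m .$$
Lemma 1 implies that $m\cdot\omega\neq0$ almost everywhere for $m\neq0$. Hence $L_0^2=\{h:\hat h_0=0\}$.

**Definition.** A function $h\in\mathcal G^\gamma$ is *elementary* if, for some $m\ne0$,
$$\operatorname{supp}h\subset O_m\qquad\text{and}\qquad h=\sum_{j\in\mathbb Z\setminus\{0\}}\hat h_{jm}.$$
The space $\mathcal D_\gamma$ consists of the finite sums of elementary functions.

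**Proof of Theorem (a).** Gevrey classes are stable under analytic changes of variables. So for $h\in\mathcal G^\gamma$, the modes $\hat h_m$ satisfy Gevrey bounds uniformly in $m$.

A spherically symmetric $h$ has only modes $(j,0)$. If it lies in $\mathcal G^\gamma\cap L_0^2$, it is elementary, because $O_{(1,0)}=\Omega^*$.

For each $m\neq0$, the functions $g\in\mathcal G^\gamma$ supported in $O_m$ are dense in $L^2(\Omega)$ by Lemma 1. For each such $g$, the function $\hat g_m+\hat g_{-m}$ is elementary. Density follows. ∎

From now on fix $h\in\mathcal D_\gamma$. Fix also a compact $\Gamma$-invariant set $\Sigma_0\subset\Omega^*$ containing the supports of its elementary summands. Constants may depend on $f_0$, $h$ and $\gamma$. By (7),
$$|\partial^\beta\Phi_t|\le C_\beta\langle t\rangle^{|\beta|}\ \text{ on }\Sigma_0,\qquad \|\nabla h^t\|_\infty\le C\langle t\rangle. \tag{9}$$

**Lemma 3 (mixing at fixed position).** *For every $N\geq1$, every $x$, and every function $g(v)\in W^{N,\infty}_{\rm loc}$,*
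$$\Big|\int h^tg\,dv\Big|\le C_N\langle t\rangle^{-N}\sum_{|\beta|\le N}\int\mathbf 1_{\Sigma_0}|\partial_v^\beta g|\,dv. \tag{10}$$
*Moreover, there is $\lambda_0>0$ such that $\|\rho[h^t]\|_\infty\le Ce^{-2\lambda_0t^\gamma}$ for $t\ge0$.*

*Proof.* We may assume that $h$ is elementary and $|t|\ge1$. Let
$$Pg=\operatorname{div}_v\Big(\frac{\nabla_v(m\cdot\omega)}{|\nabla_v(m\cdot\omega)|^2}\,g\Big).$$
Its coefficients are analytic on $O_m$. Integration by parts gives
$$\int h^tg\,dv=\sum_{j\ne0}(ijt)^{-N}\int e^{-ijt\,m\cdot\omega}P^N(\hat h_{jm}\,g)\,dv .$$
Since $\|\hat h_{jm}\|_{C^N}$ decays rapidly in $j$, this proves (10).

Locally, an analytic change of variables and an analytic integrating factor conjugate $P$ to a coordinate derivative. Hence $|P^N\hat h_{jm}|\le C^{N+1}(N!)^{1/\gamma}$, uniformly in $j$. Taking $g=1$ gives
$$\|\rho[h^t]\|_\infty\le C\,(CN^{1/\gamma}/t)^N\qquad(N\ge2).$$
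For large $t$, choose $N=\lfloor(t/eC)^\gamma\rfloor$. ∎

## 4. The linearised group grows at most linearly

Let $\mu=|\varphi'(E)|$, which is positive and bounded on $\Omega$, and let $H=L^2(\Omega,\mu\,dz)$. On $H$, the operator $D$ is the skew-adjoint generator of $g\mapsto g\circ\Phi_t$. Let $Q$ be the orthogonal projection onto
$$H_1=(\ker D)^\perp=\overline{\operatorname{ran}D}.$$

Any $\psi(x)\in\dot H^1(\mathbb R^3)$ lies in $\operatorname{dom}D$, and $\|D\psi\|_H\le C\|\nabla\psi\|_2$. Define $Kg=-U[\mu g]$. By elliptic regularity, $K$ is compact and self-adjoint on $H$, and $DK$ is bounded. Also,
$$\langle Kg,g\rangle_H=\frac1{4\pi}\|\nabla U[\mu g]\|_2^2 .$$
The operator $\mathcal L=D-DK$ therefore generates a group on $H_1$.

**Lemma 4.** *On $H_1$ we have $\|e^{t\mathcal L}\|\le C\langle t\rangle$.*

*Proof.* We first prove Antonov's inequality
$$\langle Kg,g\rangle_H\le\|g\|_H^2\qquad(g\in H_1), \tag{11}$$
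following the classical arguments [An, KS, GR, LMR]. Averaging over rotations is an orthogonal projection commuting with $K$ and $D$. So it suffices to treat two cases.

*Case 1: $g$ has rotational average zero.* Then $\psi=-U[\mu g]$ has zero spherical means. Let $n(r)=\int\mu\,dv$, so that $\rho_0'=-nU_0'$. Differentiating Poisson's equation shows that $\zeta=U_0'>0$ solves
$$-\Delta\zeta+2r^{-2}\zeta=4\pi n\zeta\qquad (r>0).$$
The existence of this positive solution gives the second inequality in
$$\int|\nabla\psi|^2dx\ge\int\big(|\partial_r\psi|^2+2r^{-2}\psi^2\big)dx\ge4\pi\int n\psi^2dx.$$
Indeed, for test functions supported in $r>0$ the difference of its two sides is $\int\zeta^2|\partial_r(\psi/\zeta)|^2dx$, and these functions are dense in $\dot H^1$. Thus $\|Kg\|_H^2\le\langle Kg,g\rangle_H$, which implies (11).

*Case 2: $g$ is spherically symmetric.* The symmetric functions in $C_c^\infty(\Omega^*)$ are dense in the symmetric subspace and invariant under the flow. They are therefore a core for $D$ on that subspace, and we may take $g=D\chi$ with $\chi$ of this type.

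The part of $\chi$ that is even in $v$ contributes an odd function to $g$. That function is annihilated by $K$ and is orthogonal to even functions. So we may assume that $\chi$ is odd. Then $\chi=y\eta$, with $y=x\cdot v$ and $\eta$ smooth. Since $D^2y=-\kappa^2y$,
$$(D\chi)^2=y^2(D\eta)^2+D(\eta^2yDy)+\kappa^2\chi^2 .$$
Hence $\|g\|_H^2\ge4\pi\int\rho_0\,\mu\chi^2dz$.

On the other hand, $\rho[\mu g]=\operatorname{div}J$ for the radial field $J=\int\mu\chi v\,dv$. So $\nabla U[\mu g]=4\pi J$. Using $\int\mu\,(v\cdot x/r)^2dv=\rho_0$ and Cauchy–Schwarz,
$$\langle Kg,g\rangle_H=4\pi\int|J|^2dx\le4\pi\int\rho_0\,\mu\chi^2dz.$$
This proves (11).

Now put $A=I-QK$ on $H_1$. It is self-adjoint and nonnegative, and $I-A$ is compact. So $\ker A$ is finite-dimensional, and $A$ is coercive on its orthogonal complement. Each $e\in\ker A$ equals $QKe$ and so lies in $\operatorname{dom}D$. Also $\mathcal L=DA$.

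Let $g(t)=e^{t\mathcal L}g(0)$ with $g(0)\in H_1\cap\operatorname{dom}D$. Skew-adjointness of $D$ shows that $\langle Ag,g\rangle_H$ is conserved. Thus the component $g_\perp$ orthogonal to $\ker A$ is bounded by $C\|g(0)\|_H$. For $e\in\ker A$,
$$\frac d{dt}\langle g,e\rangle_H=-\langle Ag_\perp,De\rangle_H$$
is then bounded as well. The lemma follows. ∎

## 5. The echo estimate

Fix any $\lambda>0$, and put $w(t)=e^{-\lambda t^\gamma}$ and $\nu=1-\gamma<1/5$. For a starting time $t_*\ge0$ and an $L^2$-valued function $G$, define
$$\|G\|_*=\sup_{t\ge t_*}\ w(t)^{-1}\,\|G\|_{L^2([t,t+1];L^2)} .$$
Constants below may depend on $\lambda$, but **not on $t_*$**.

For $p\ge0$ and $p'\in\mathbb R$,
$$\sum_{j\ge0}(1+j)^p\langle t+j\rangle^{p'}w(t+j)\le C\langle t\rangle^{p'+(p+1)\nu}w(t). \tag{12}$$
To see this for $t\geq1$, split the sum at $j=t$ and use $(t+j)^\gamma-t^\gamma\ge c\min(jt^{-\nu},j^\gamma)$. The case $t\le1$ is immediate. Consequently, for $t\geq t_*$,
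$$\int_t^\infty\langle s-t\rangle^p\|G(s)\|_2\,ds\le C\langle t\rangle^{p'+(p+1)\nu}w(t)\,\|\langle \cdot\rangle^{-p'}G\|_*. \tag{13}$$

**Lemma 5 (averaging).** *Let $\phi$ be smooth on $[0,1]\times\Omega^*$. Let $g\in L^2([0,1]\times\mathbb R^3)$ be real, with spatial Fourier support in $|\xi|\ge k\ge1$. Then*
$$\Big\|\int_0^1\phi(t,z)\,g(t,X_t(z))\,dt\Big\|_{L^2(\Sigma_0)}\le C_\phi\,k^{-1/2}\|g\|_{L^2}.$$

*Proof.* We split $[0,1]$ into finitely many intervals of a small length $\tau_0$ and treat one of them. Insert a nonnegative cutoff in $C_c^\infty(\Omega^*)$ equal to $1$ on $\Sigma_0$, expand the square, and change variables by $\Phi_t$. We must then bound $\iint I(t,s)\,dt\,ds$, where
$$I(t,s)=\int c(t,s,z)\,g(t,x)\,g(s,X_\tau(z))\,dz,\qquad \tau=s-t,\quad|\tau|\le\tau_0 .$$
Here $c$ is smooth and supported in a fixed compact subset of $\Omega^*$. By Cauchy–Schwarz and Liouville's theorem, $|I|\le C\|g(t)\|_2\|g(s)\|_2$.

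On that compact set, $\nabla_vX_\tau=\tau M(\tau,z)$ with $M$ smooth and $M(0,z)=\mathrm{Id}$. For small $\tau_0$ the matrix $M$ is invertible, and for any function $G(x)$,
$$(\nabla G)(X_\tau)=\tau^{-1}M^{-\top}\nabla_v[G(X_\tau)].$$
Write $g(s)=\Delta G$ with $\|G\|_2\le k^{-2}\|g(s)\|_2$, and integrate by parts twice in $v$. No derivative falls on $g(t,x)$. Hence
$$|I(t,s)|\le C\min\{1,(k|t-s|)^{-2}\}\,\|g(t)\|_2\|g(s)\|_2 .$$
This kernel has integral $O(1/k)$, so Young's inequality finishes the proof. ∎

Set
$$\delta=\tfrac12\min\{1-5\nu,\ \tfrac12-2\nu\}>0 .$$

**Lemma 6 (echoes).** *Let $W(t)\in\dot H^1(\mathbb R^3)$ with $\|\nabla W\|_*<\infty$, and put*
$$q_1(t)=-\int_t^\infty\big(\nabla W(s)\cdot\nabla_vh^s\big)\circ\Phi_{s-t}\,ds .$$
*Then $\|\langle t\rangle^{2\nu+\delta}\,\nabla U[q_1]\|_*\le C\|\nabla W\|_*$.*

*Proof.* The integral converges in $L^2$ by (9) and (13). Let $\{F,G\}=\nabla_xF\cdot\nabla_vG-\nabla_vF\cdot\nabla_xG$. For $\psi,W\in\dot H^1(\mathbb R^3)$ define
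$$B_{t,s}(\psi,W)=\int h\,\{\psi\circ\Phi_t,\,W\circ\Phi_s\}\,dz .$$
The flow is symplectic, and $\int F\{G,h\}=\int h\{F,G\}$. Therefore
$$\int q_1(t)\,\psi\,dz=-\int_t^\infty B_{t,s}(\psi,W(s))\,ds, \tag{14}$$
$$B_{t,s}(\psi,W)=-\int h^s\,\nabla W\cdot\nabla_v(\psi\circ\Phi_{t-s})\,dz=\int h^t\,\nabla\psi\cdot\nabla_v(W\circ\Phi_{s-t})\,dz. \tag{15}$$

Fix $t_0\ge t_*$. Let $I_j=[t_0+j,t_0+j+1]$ and $N_j=\|\nabla W\|_{L^2(I_j\times\mathbb R^3)}$. For $\psi(t,x)$ with $\|\nabla\psi\|_{L^2(I_0\times\mathbb R^3)}\le1$, put
$$\mathcal B_j=\int_{I_0}\int_{I_j\cap\{s>t\}}B_{t,s}(\psi(t),W(s))\,ds\,dt .$$
We claim that
$$|\mathcal B_0|\le C\langle t_0\rangle^{\delta-1/2}N_0,\qquad |\mathcal B_j|\le C(1+j)^2\langle t_0\rangle^{\delta-1}N_j\quad(j\ge1). \tag{16}$$

Let $k=\langle t_0\rangle^{1-\delta}/(1+j)$. By (9) and (15), we always have $|\mathcal B_j|\le C(1+j)N_j$. This proves (16) if $k<1$. If $k\ge1$, split $\psi$ and $W$ into their parts with spatial frequency at most $k$ and greater than $k$.

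*One function has low frequency.* Suppose it is $\psi$. By (9), the chain rule and Liouville's theorem,
$$\sum_{|\beta|\le N}\|\partial_v^\beta\nabla_v(\psi\circ\Phi_{t-s})\|_{L^2(\Sigma_0)}\le C_N(1+j)^{N+1}k^N\|\nabla\psi\|_2 .$$
Apply (10) to the $v$-integral in the first formula of (15). Since $\nabla W$ does not depend on $v$, we get
$$|B_{t,s}(\psi,W)|\le C_N(1+j)\langle t_0\rangle^{-\delta N}\|\nabla\psi\|_2\|\nabla W\|_2 .$$
If instead $W$ has low frequency, the second formula of (15) gives the same bound. With $N\ge1/\delta$, these contributions satisfy (16).

*Both functions have high frequency, and $j\ge1$.* Define
$$\bar\psi=\int_0^1\psi(t_0+t)\circ\Phi_t\,dt,\qquad \bar W=\int_0^1W(t_0+j+s)\circ\Phi_s\,ds .$$
Then $\mathcal B_j=\int h^{t_0}\{\bar\psi,\bar W\circ\Phi_j\}\,dz$. Apply Lemma 5 with $\phi$ an entry of $\nabla X_t$. It gives
$$\|\nabla\bar\psi\|_{L^2(\Sigma_0)}\le Ck^{-1/2},\qquad\|\nabla\bar W\|_{L^2(\Sigma_0)}\le Ck^{-1/2}N_j.$$
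By (9), $|\mathcal B_j|\le C(1+j)k^{-1}N_j$, as claimed.

*Both functions have high frequency, and $j=0$.* For fixed $s$, apply Lemma 5 to $\mathbf 1_{t<s}\nabla\psi(t)$ only, and then integrate in $s$. This gives $|\mathcal B_0|\le Ck^{-1/2}N_0$ and completes the proof of (16).

Finally, $\|\nabla U[q]\|_2=4\pi\sup\{\int q\psi\,dz:\|\nabla\psi\|_2\le1\}$. Summing (16) by means of (12), we obtain
$$\|\nabla U[q_1]\|_{L^2(I_0\times\mathbb R^3)}\le C\langle t_0\rangle^{\delta}\big(\langle t_0\rangle^{-1/2}+\langle t_0\rangle^{3\nu-1}\big)w(t_0)\|\nabla W\|_* .$$
By the choice of $\delta$, the power of $\langle t_0\rangle$ in each term is at most $-2\nu-\delta$. ∎

## 6. The main linear estimate

For $0<\varepsilon\le1$ put $F(t)=f_0+\varepsilon h^t$. It is supported in $\overline\Omega$, solves $(\partial_t+D)F=0$, and satisfies $|\nabla F|\le C\langle t\rangle$.

**Proposition 7.** *There are $c_*,C>0$ such that the following holds whenever $\varepsilon\langle t_*\rangle^{-\delta}\le c_*$. Let $q\in C([t_*,\infty);L^2)$ and $G$ be supported in $\Sigma$, with $\|q(t)\|_2\to0$. Suppose that*
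$$(\partial_t+D)q=\nabla W\cdot\nabla_vF+\operatorname{div}_vG,\qquad W=U[q]+W_{\rm ext},$$
*and that $\|\nabla W\|_*<\infty$. Then*
$$\|\nabla W\|_*\le C\|\langle t\rangle\nabla W_{\rm ext}\|_*+C\|\langle t\rangle^2G\|_* .$$

*Proof.* Assume that the right side is finite. Since $\nabla_vf_0=-\mu v$, we decompose
$$q=\mu g+\varepsilon q_1+q_2,\qquad g(t)=\int_t^\infty(DW(s))\circ\Phi_{s-t}\,ds\in H_1,$$
with $q_1$ as in Lemma 6. The remainder $q_2$ is supported in $\Sigma$, tends to zero in $L^2$, and solves $(\partial_t+D)q_2=\operatorname{div}_vG$.

Testing the last equation against $\psi\circ\Phi_{t-s}$, with $\psi\in C_c^\infty(\mathbb R^3)$, gives
$$\int q_2(t)\psi\,dz=\int_t^\infty\!\!\int G(s)\cdot\nabla_v(\psi\circ\Phi_{t-s})\,dz\,ds.$$
By Lemma 2,
$$\|\nabla U[q_2(t)]\|_2\le C\int_t^\infty\langle s-t\rangle^4\|G(s)\|_2\,ds .$$
By (13) and $7\nu<2$, it follows that
$$\|\langle t\rangle^{2\nu}\nabla U[q_2]\|_*\le C\|\langle t\rangle^2G\|_*. \tag{17}$$

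Let $S=W_{\rm ext}+\varepsilon U[q_1]+U[q_2]$, so that $W=S+U[\mu g]$. The equation $(\partial_t+D)g=-DW$ becomes $(\partial_t+\mathcal L)g=-DS$, in the mild sense. By (13), $g$ decays faster than any power of $t$. Lemma 4 therefore allows us to write
$$g(t)=\int_t^\infty e^{(s-t)\mathcal L}DS(s)\,ds,$$
and it gives
$$\|\nabla W(t)\|_2\le\|\nabla S(t)\|_2+C\int_t^\infty\langle s-t\rangle\|\nabla S(s)\|_2\,ds .$$
Using (13), Lemma 6 and (17), we conclude that
$$\begin{aligned}\|\nabla W\|_*&\le C\|\langle t\rangle^{2\nu}\nabla S\|_*\\
&\le C\|\langle t\rangle\nabla W_{\rm ext}\|_*+C\varepsilon\langle t_*\rangle^{-\delta}\|\nabla W\|_*+C\|\langle t\rangle^2G\|_* .\end{aligned}$$
For small $c_*$, the middle term is absorbed. ∎

## 7. Proof of Theorem (b) and (c)

Assume $f_0+h\ge0$, so that $F\ge0$. Take $\lambda=\lambda_0$ from Lemma 3. We assume that $\varepsilon\langle t_*\rangle^{-\delta}$ is sufficiently small. This covers both $\varepsilon=1$ with $t_*$ large, and $\varepsilon$ small with $t_*=0$.

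For $n>t_*$, let $f^n$ be the solution of (1) with $f^n(n)=F(n)$. Put $u=f^n-F$ and $V=U[f^n]-U_0$ for $t\le n$, and extend both by zero for $t>n$. Then
$$(\partial_t+D)u=\nabla V\cdot\nabla_vF+\operatorname{div}_v(u\nabla V),\qquad V=U[u]+\varepsilon\mathbf 1_{t\le n}U[h^t]. \tag{18}$$
Below, $C$ and $c$ may change from line to line. They are independent of $n$, $\varepsilon$ and $t_*$.

### Step 1. Uniform decay

Suppose that on some interval $[t_1,n]\subset[t_*,n]$,
$$\operatorname{supp}f^n(t)\subset\Sigma,\qquad\|u(t)\|_\infty\le c_1\langle t\rangle^{-2}, \tag{19}$$
where $c_1$ is a small fixed constant. This holds for $t_1$ near $n$.

Apply Proposition 7 to (18), with starting time $t_1$ and $G=u\nabla V$. The norm $\|\nabla V\|_*$ is finite because $V=0$ for $t>n$. We have $\|\langle t\rangle^2G\|_*\le Cc_1\|\nabla V\|_*$, and this term is absorbed. Lemma 3 bounds the external term. Hence
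$$\|\nabla V\|_*\le C\varepsilon. \tag{20}$$

Equation (18) also reads $(\partial_t+D-\nabla V\cdot\nabla_v)u=\nabla V\cdot\nabla_vF$. The flow on the left preserves measure, so
$$\|u(t)\|_p\le C\int_t^\infty\langle s\rangle\|\nabla V(s)\|_p\,ds\qquad(2\le p\le\infty). \tag{21}$$
The function $\varrho=\rho[f^n]-\rho_0$ is supported in a fixed ball and satisfies $\|\varrho\|_p\le C\|u\|_p+C\varepsilon w$. We also have the elliptic bounds
$$\|\nabla V\|_6\le C\|\varrho\|_2,\qquad\|\nabla V\|_\infty\le C\|\varrho\|_6 .$$
Starting from (20), use (21) and (12) successively with $p=2,6,\infty$. This gives
$$\|u\|_2\le C\varepsilon\langle t\rangle^2w,\qquad \|u\|_6\le C\varepsilon\langle t\rangle^4w,\qquad \|u\|_\infty\le C\varepsilon\langle t\rangle^6w.$$
Therefore, on $[t_1,n]$,
$$\|u(t)\|_\infty+\|\varrho(t)\|_\infty+\|\nabla V(t)\|_\infty\le C\varepsilon e^{-ct^\gamma}. \tag{22}$$

Along characteristics of $f^n$ we have $\dot E=-v\cdot\nabla V$. Since $E\le E_0$ on $\operatorname{supp}f^n(n)$, it follows that $E\le E_0+C\varepsilon e^{-ct^\gamma}$ on $\operatorname{supp}f^n(t)$.

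For $t\geq t_*$ we have $\varepsilon\langle t\rangle^2e^{-ct^\gamma}\le C\varepsilon\langle t_*\rangle^{-\delta}$, which is small. Both conditions in (19) are thus strictly improved. By continuity, (19) and (22) hold on all of $[t_*,n]$.

### Step 2. Uniform Lipschitz bounds

Let $\Psi_{s,t}$ be the characteristic flow of $f^n$ from time $t$ to time $s$. Fix $t\in[t_*,n]$ and put $\Xi=\Phi_{-n}\circ\Psi_{n,t}$. Then
$$f^n(t)=(f_0+\varepsilon h)\circ\Xi .$$

For $z\in\operatorname{supp}f^n(t)$ and $t\le s\le n$, compare $Z(s)=\Psi_{s,t}z$ with $Z^0(s)=\Phi_s(\Xi z)$. Both lie in $\Sigma$, and they agree at $s=n$. Differentiate $\Phi_{s-\tau}Z(\tau)$ in $\tau$ and use Lemma 2 to get
$$|Z(s)-Z^0(s)|\le C\int_s^n\langle\tau-s\rangle^4\|\nabla V(\tau)\|_\infty d\tau\le C\varepsilon e^{-cs^\gamma}.$$

Consider the matrix $M(s)=\nabla\Phi_{-s}(Z^0(s))\,\nabla\Psi_{s,t}(z)$, for which $M(n)=\nabla\Xi(z)$. The two variational equations, Lemma 2, and the Lipschitz continuity of $\nabla^2U_0$ give
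$$|M'(s)|\le C\langle s\rangle^8\big(|Z(s)-Z^0(s)|+\|\nabla^2V(s)\|_\infty\big)|M(s)| .$$
Thus, in operator norm,
$$|\nabla\Xi(z)|\le\sup_\Sigma|\nabla\Phi_{-t}|\ \exp\Big(C\varepsilon+C\int_t^n\langle s\rangle^8\|\nabla^2V(s)\|_\infty ds\Big). \tag{23}$$

Let $\Lambda(s)=2+\|\nabla f^n(s)\|_\infty$. Splitting the singular integral for $\nabla^2V$ at distance $\ell\le1$ gives the standard bound
$$\|\nabla^2V\|_\infty\le C\|\varrho\|_\infty(1+|\log\ell|)+C\ell\|\nabla\varrho\|_\infty .$$
Choose $\ell=\varepsilon e^{-s}/\Lambda(s)$. By (22),
$$\|\nabla^2V(s)\|_\infty\le C\varepsilon^{1/2}e^{-cs^\gamma}\log\Lambda(s).$$
Inserting this in (23) yields
$$\log\Lambda(t)\le C+4\log\langle t\rangle+C\int_t^ne^{-cs^\gamma}\log\Lambda(s)\,ds .$$
Gronwall's inequality gives
$$\|\nabla f^n(t)\|_\infty\le C\langle t\rangle^4\qquad(t_*\le t\le n). \tag{24}$$

The argument of the exponential in (23) is therefore $O(\varepsilon^{1/2})$. If $t_*=0$, take $t=0$ and use that $\Xi$ preserves measure. We obtain
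$$\|\nabla f^n(0)\|_2\le(1+C\varepsilon^{1/2})\,\|\nabla(f_0+\varepsilon h)\|_2. \tag{25}$$

### Step 3. Passage to the limit

By (19), (24) and the equation, the $f^n$ are uniformly Lipschitz in $(t,z)$ on bounded subintervals of $[t_*,\infty)$, with supports in $\Sigma$. A subsequence converges locally uniformly to a solution $f^\varepsilon$. It satisfies (22) and (24), and also (25) if $t_*=0$. Extend it to all times by global well-posedness.

With $\varepsilon=1$, this proves existence in (b), after enlarging $C$ to cover $[0,t_*]$.

With $\varepsilon$ small and $t_*=0$, it proves the estimate in (c), and hence $f^\varepsilon(0)\to f_0$ uniformly. By (25),
$$\limsup_{\varepsilon\to0}\|\nabla f^\varepsilon(0)\|_2\le\|\nabla f_0\|_2 .$$
So $f^\varepsilon(0)$ converges to $f_0$ weakly in $H^1$, with convergence of norms. The convergence is therefore strong.

### Step 4. Uniqueness

Take $\varepsilon=1$. Let $f$ be the solution just constructed, and let $\tilde f$ be another solution as in (b). Denote their potential perturbations by $V$ and $\tilde V$.

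Consider a characteristic of $\tilde f$ on which $\tilde f>0$. By (2), $F$ is eventually positive along it, so eventually $E<E_0$ along it. Since $|\dot E|\le Ce^{-ct^\gamma}$ uniformly over such characteristics, we have $\operatorname{supp}\tilde f(t)\subset\Sigma$ for large $t$.

Put $q=\tilde f-f$ and $W=U[q]$. Choose $\lambda>0$ so small that $\|\nabla W\|_*<\infty$. The difference satisfies
$$(\partial_t+D-\nabla\tilde V\cdot\nabla_v)q=\nabla W\cdot\nabla_vf .$$
Since $q(t)\to0$, (24) and (13) give $\|q(t)\|_2\le C\langle t\rangle^5w(t)\|\nabla W\|_*$ for $t\ge t_*$.

The same equation can be written as
$$(\partial_t+D)q=\nabla W\cdot\nabla_vF+\operatorname{div}_vG,\qquad G=(\tilde f-F)\nabla W+q\nabla V .$$
By (2) and the bound on $q$,
$$\|\langle t\rangle^2G\|_*\le Ce^{-ct_*^\gamma}\|\nabla W\|_* .$$
For large $t_*$, Proposition 7 forces $\nabla W=0$ on $[t_*,\infty)$. Then $q=0$ there. Uniqueness for the Cauchy problem gives $\tilde f=f$ for all times. ∎

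## 8. Proof of the Corollary

By (10), $h^t\rightharpoonup0$, while $\|h^t\|_2=\|h\|_2$. With (2), this gives the first two claims. Applying (10) with $N=1$ and $g=f(t)-f_0$ gives
$$\|h\|_2^2+o(1)=\int h^t\,(f(t)-f_0)\,dz\le C\langle t\rangle^{-1}\big(1+\|\nabla_vf(t)\|_2\big),$$
which is the third.

For the last claim, choose a nonzero, nonnegative $\chi=\chi(E,L)\in\mathcal G^\gamma$, and let
$$h=\varepsilon\chi\,x\cdot v=\varepsilon D(\chi r^2/2).$$
This function is spherically symmetric and lies in $L_0^2$, so $h\in\mathcal D_\gamma$. For small $\varepsilon$ we have $f_0+h\ge0$. By (c), the initial data of the associated solutions tend to $f_0$ as $\varepsilon\to0$.

Suppose that the potential were constant on $[t_1,\infty)$. It would equal $U_0$ there. Then $f-f_0-h^t$ would be transported by $\Phi$ and tend to zero uniformly, so it would vanish. Hence $\rho[h^t]=0$ for $t\ge t_1$, and the function
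$$I(t)=\int|x|^2h^t\,dz=\int|X_t|^2h\,dz$$
would vanish for $t\geq t_1$. But $I$ is real analytic on $\mathbb R$, and $I'(0)=2\varepsilon\int\chi\,(x\cdot v)^2dz>0$. This is a contradiction. ∎
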